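\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\title[The $k$-tuples conjecture for products of two primes]{Small gaps between almost primes and the $k$-tuples conjecture for products of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Erd\H{o}s and Mirsky \cite{EM} asked whether $d(x)=d(x+1)$ has infinitely many solutions, and Heath-Brown \cite{HB1} showed that it does. Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY2} were able to prescribe the shape of the factorizations of $x$ and $x+1$. With Panidapu and Schettler \cite{GGPPSY} they did the same for $x$ and $x+h$, for any shift $h$, using numbers with five or seven distinct prime factors. Behind these results lies the nearest relative of the prime $k$-tuples conjecture: are $x+h_1,\ldots,x+h_k$ infinitely often all products of \emph{exactly two} primes?

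This question is subject to the parity problem. For $k=2$ the answer is yes for some two of any three admissible shifts \cite{GGPY1}. Maynard \cite{May} proved the prime $k$-tuples conjecture for a small positive proportion of tuples (see Pintz \cite{Pin} for $k=2$), and doubling gives the same for products of two primes. For a given admissible tuple, the sieve yields $O(\log k)$ prime factors in each entry \cite{HB2}. Recent preprints \cite{OAI,LWW,Hug} overcome the parity problem for a pair of numbers. For example, \cite[Theorem 12]{Hug} produces shifted primes with a certain large fixed number of prime factors. Those arguments get their savings from many small prime factors, and they do not treat products of two primes or longer tuples.

In this paper we pass from a positive proportion of tuples to almost all tuples, provided the shifts are divisible by a fixed integer.

\begin{thm}\label{E2}
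For every $k\geq 2$ there is a positive integer $M$ with the following property. For all but $o(X^k)$ of the $k$-tuples $(h_1,\ldots,h_k)$ of multiples of $M$ in $[1,X]$, there are infinitely many $x$ such that each of $x+h_1,\ldots,x+h_k$ is a product of exactly two distinct primes.
\end{thm}

In particular, almost every multiple of a certain integer is infinitely often the difference of two products of two primes. We prove the same statement for every shape of factorization other than those of the primes and the powerful numbers (Theorem \ref{main}). Thus for every even $A\geq4$ there is an $M$ such that, for almost all $k$-tuples of multiples of $M$,
\[
d(x+h_1)=\cdots=d(x+h_k)=A \mbox{ for infinitely many positive integers $x$.}
\]
These results fall short of the full conjecture. The integer $M$ is ineffective, and no particular tuple, such as $(0,2)$, is shown to work.

Several ingredients are borrowed. The use of relations between linear forms comes from \cite{HB1,GGPY2,GGPPSY}. The sieve input is the second moment argument of Banks, Freiberg and Maynard \cite{BFM}. Averaging over prime dilates goes back to Daboussi and K\'atai \cite{Kat}, and it is central to Tao's work \cite{Tao} on correlations. A chain of rapidly growing moduli appears in Kamae and Mend\`es France \cite{KMF}. The new ingredient is Theorem \ref{family}. It builds a family of linear forms, suitable for the sieve, whose relation values lie in any prescribed set of tuples having positive upper density among the multiples of every integer. We apply it to the set of tuples for which the conjecture fails.

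\section{Notation and Preliminaries}

A \emph{linear form} is a polynomial $L(m)=\alpha m+b$ with integer coefficients and \emph{slope} $\alpha>0$. A finite family of distinct forms is \emph{admissible} if no prime divides their product for every integer $m$. Two members $\alpha m+b$ and $\alpha'm+b'$ of such a family have nonzero \emph{determinant} $\alpha b'-\alpha'b$. The \emph{exponent pattern} of a positive integer is the multiset of exponents in its prime factorization. We write $\E$ for the average over a finite set, $\ee(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. The letter $p$ always denotes a prime.

The first tool is the construction in the proof of \cite[Theorem 2]{GGPPSY}.

\begin{thm}[Adjoining Primes]\label{adjoin}
To each form $L$ of an admissible family attach a positive integer $r_L$. Suppose these integers are coprime to each other and to all slopes and determinants of the family. Then there are integers $r>0$ and $m_0$ such that the polynomials $L(rm+m_0)/r_L$ make up an admissible family of linear forms.
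\end{thm}

The second is a theorem of Erd\H{o}s \cite{Erd} on hypergraphs. (Sets of unequal size are reduced to sets of equal size by passing to random subsets.)

\begin{thm}\label{box}
Let $V,T\geq1$ be integers and let $\delta>0$. If the finite sets $C_1,\ldots,C_V$ are large enough in terms of $V,T,\delta$, then every subset of $C_1\times\cdots\times C_V$ of density at least $\delta$ contains a product of $V$ sets of size $T$.
\end{thm}

The third is a version of \cite[Theorem 4.3]{BFM}. That theorem is stated for forms of slope $1$, so we include the argument.

\begin{thm}\label{classes}
For every $V$ there is a $T=T(V)$ with the following property. If an admissible family is divided into $V$ classes of $T$ forms each, then for infinitely many positive $m$ at least $V/50$ of the classes contain a form $L$ with $L(m)$ prime.
\end{thm}

\begin{proof}
Let $L_1,\ldots,L_\kappa$ be the forms, where $\kappa=VT$. Let $x\to\infty$, put $W=\prod_{p\leq\log\log\log x}p$, and let $m\in[x,2x]$ run over a class modulo $W$ on which all the forms are coprime to $W$. Write $\sum^*$ for the sum over these $m$, multiplied by $(W/x)(\varphi(W)\log x/W)^{\kappa}$. For smooth compactly supported $F$ on $[0,\infty)$ put $\lambda_F(n)=\sum_{d\mid n}\mu(d)F(\log d/\log x)$. If the right endpoints of the supports of all the $F_i$ and $G_i$ add up to less than $1/2$, then
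\begin{equation}\label{poly}
{\sum}^*\prod_{i}\lambda_{F_i}(L_i(m))\lambda_{G_i}(L_i(m))=\prod_i\int_0^\infty F_i'G_i'+o(1).
\end{equation}
This remains true if, for one index $i$, the factor on the left is replaced by the indicator that $L_i(m)$ is prime and the factor on the right by $1$. For slope $1$ these are Theorems 3.6(i) and 3.5(i) of \cite{Pol}, deduced there from Lemma 4.1 and the Bombieri--Vinogradov theorem. The deduction is the same for general slopes. Indeed, every prime dividing a slope or a determinant divides $W$, and $\varphi(\alpha q)=\alpha\varphi(q)$ for a slope $\alpha$ and a multiple $q$ of $W$.

Take $\psi(t)=c/t$ on $[\eta,1/20]$ and $\psi=0$ elsewhere, with $c>0$ and $\eta$ determined by $\int\psi^2=1$ and $\int t\psi^2=1/(40\kappa)$. Then $\eta\leq 1/(40\kappa)$, and $\tau=\int\psi$ satisfies $\kappa\tau^2=\frac1{40}\log\frac1{20\eta}$. Choose $T$ so large that $\Gamma=T\tau^2\geq1$. Let $\Phi$ be $\prod_i\psi(t_i)$ restricted to $\sum t_i\leq1/10$. Then
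\begin{equation}\label{norms}
\|\Phi\|_2^2\leq1,\qquad \frac{\tau^2}2\leq\Big\|\int\Phi\,dt_i\Big\|_2^2\leq\tau^2,\qquad \Big\|\iint\Phi\,dt_i\,dt_j\Big\|_2^2\leq\tau^4,
\end{equation}
where the lower bound is Markov's inequality for the event $\sum_{j\neq i}t_j>1/20$.

Approximate $\Phi$ in $L^2$ by a finite sum of products $\prod_i\phi_i(t_i)$ of smooth functions, each product supported in $\sum t_i\leq1/8$. Replace each $\phi_i(t_i)$ by $\lambda_{F_i}(L_i(m))$, where $F_i(t)=\int_t^\infty\phi_i$, and let $\omega(m)$ be the square of the resulting sum. By \eqref{poly}, and up to arbitrarily small errors, the first two quantities in \eqref{norms} are the total weight $\sum^*\omega(m)$ and the weight of those $m$ with $L_i(m)$ prime.

If $L_i(m)$ and $L_j(m)$ are both prime, we may replace their factors by $F_i(0)$ and $F_j(0)$. We then majorize the indicator that $L_j(m)$ is prime by $\lambda_G(L_j(m))^2$, where $G$ is supported in $[0,1/10]$, $G(0)=1$ and $\int G'^2\leq11$. Since $2(1/8+1/10)<1/2$, the weight of these $m$ is at most $11\tau^4$, again up to an arbitrarily small error.

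The number of primes in a given class therefore has first moment at least $\Gamma/2$ and second moment at most $\Gamma+11\Gamma^2\leq12\Gamma^2$, up to such errors. By Cauchy's inequality the class contains a prime on at least $1/49$ of the total weight. Now sum over the classes.
\end{proof}

\begin{rem}\label{idea}
Suppose $a_1,\ldots,a_k$ are distinct primes dividing $\ell$, and let $L_j(m)=(\ell/a_j)m+b_j$. Then
\[
a_jL_j(m)=\ell m+a_jb_j.
\]
If all the $L_j(m)$ are prime, we obtain $k$ products of two primes with shifts $a_jb_j$. A single form takes part in many relations of this kind, with a different multiplier $a_j$ each time, and its constant term is dilated accordingly. A set of shifts cannot be adapted to all these dilations at once, except through congruences to small moduli. The integer $M$ removes those congruences.
\end{rem}

\section{Shifts which are Divisible by a Fixed Integer}

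Fix $k\geq2$ and a nonempty exponent pattern $\mathscr{P}$. Call $h\in\Z^k$ \emph{good} if there are pairwise coprime integers $c_1,\ldots,c_k$, each with exponent pattern $\mathscr{P}$, such that
\[
\frac{x+h_1}{c_1},\ \ldots,\ \frac{x+h_k}{c_k}
\]
are simultaneously prime for infinitely many $x$. In that case all the $x+h_j$ have exponent pattern $\mathscr{P}\cup\{1\}$ infinitely often.

\begin{thm}\label{main}
There is a positive integer $M=M(k,\mathscr{P})$ such that all but $o(X^k)$ elements of $(M\Z)^k\cap[1,X]^k$ are good.
\end{thm}

Theorem \ref{E2} is the case $\mathscr{P}=\{1\}$, and the statement about $d(x)$ is the case $\mathscr{P}=\{A/2-1\}$. We deduce Theorem \ref{main} from the following result, which is proved in the next two sections.

\begin{thm}\label{family}
Let $\gamma$ be a positive integer. Let $B\subset\Z^k$ be invariant under permutations of the coordinates and under translation by multiples of $(1,\ldots,1)$. Suppose that for every positive integer $M$,
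\begin{equation}\label{dense}
\limsup_{X\to\infty}X^{-k}\,\big|B\cap(M\Z)^k\cap[1,X]^k\big|>0.
\end{equation}
Then for some $V$ there is an admissible family, divided into $V$ classes of $T(V)$ forms each, with the following property. Any subfamily meeting at least $V/50$ classes contains forms $L_1,\ldots,L_k$ such that
\begin{equation}\label{relation}
a_jL_j(m)=\ell m+h_j\qquad(1\leq j\leq k)
\end{equation}
for some $\ell$, some $h\in B$, and some $\gamma$th powers $a_1,\ldots,a_k$ of distinct primes.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be the set of tuples which are not good. It has the required invariance, and if the theorem is false it satisfies \eqref{dense}. Write $\mathscr{P}=\{\gamma\}\cup\mathscr{P}'$ and take the family given by Theorem \ref{family}. Apply Theorem \ref{adjoin} with integers $r_L$ of pattern $\mathscr{P}'$ (so $r_L=1$ if $\mathscr{P}'$ is empty), and then apply Theorem \ref{classes}.

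We find infinitely many $m$ for which at least $V/50$ classes contain a form $L$ with $L(m)/r_L$ prime. For each such $m$, some $k$ of these forms satisfy \eqref{relation}. Each $a_j$ divides the slopes of the other $k-1$ forms, so there are only finitely many such relations, and one of them occurs infinitely often. Its tuple $h\in B$ is then good, with $c_j=a_jr_{L_j}$ and $x=\ell m$. This is a contradiction.
\end{proof}

\section{Averages over the Multipliers}

From now on $B$ and $\gamma$ are as in Theorem \ref{family}. \emph{Implied constants depend only on $k$ and $\gamma$.} Let $B(M,X)$ be the set of $h\in B$ all of whose differences $h_i-h_j$ are multiples of $M$ lying in $[-X,X]$. By \eqref{dense} and translation invariance, for each $M$ there is a $\beta(M)\in(0,1]$ such that
\begin{equation}\label{beta}
|\{h\in B(M,X):h_1=0\}|\geq\beta(M)X^{k-1}
\end{equation}
for arbitrarily large $X$.

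Put $s=50k$. We choose parameters in the following order. Each is taken sufficiently large in terms of $k$, $\gamma$ and those before it, unless its value is specified.
\begin{enumerate}[(i)]
\item An integer $R$, depending only on $k$ and $\gamma$.
\item Integers $4k=w_1<w_2<\cdots<w_{R+1}$. We put $Q_i=w_i!$ and $\beta_i=\beta(Q_i)$, and $w_{i+1}$ is large in terms of $w_i$ and $\beta_i$.
\item An integer $P\geq w_{R+1}^2$, and $s$ disjoint sets of $N\gg P/\log P$ primes in $(P,2P]$, each set having equally many primes in every reduced class modulo $Q_{R+1}$. Let $\A_1,\ldots,\A_s$ be the sets of their $\gamma$th powers.
\item An integer $n$. We put $V=sN^{s-1}n^R$, $T=T(V)$ and $K=\max(VT,2P)$.
\item A multiple $Y_{R+1}$ of $(K!)^{\gamma+1}$.
\item For $i=R,R-1,\ldots,1$ in turn: a multiple $H_i$ of $(K!)^{\gamma+1}$, then an $X_i$ for which \eqref{beta} holds with $M=Q_i$, and then the least multiple $Y_i$ of $Y_{i+1}$ with $P^{\gamma s}Y_i\geq2X_i$.
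\end{enumerate}

For $\mathbf a\in\A_1\times\cdots\times\A_s$ we always write $\ell=a_1\cdots a_s$. Note that
\[
2X_i\leq\ell Y_i\ll X_i.
\]
A \emph{slope of type $j$} is a number $\alpha=\ell/a_j$. There are $N^{s-1}$ slopes of each type, and a slope determines its type.

For $q\leq(2P)^{\gamma s}$, the proportion of $\A_j$ in any one class modulo $q$ is
\begin{equation}\label{spread}
\ll q^{-1/2}+P^{-1/4}.
\end{equation}
Indeed, apart from $O(1)$ primes dividing $q$, the primes concerned lie in $O_\epsilon(q^\epsilon)$ reduced classes. We count those in each class by the Brun--Titchmarsh inequality if $q\leq P^{1/2}$, and trivially otherwise.

A \emph{cell of level $i$} is a pair $C=(J,r)$, where $J=[zY_i,(z+1)Y_i)$ with $z\in\Z$, and $r$ is a reduced class modulo $Q_i$. For a slope $\alpha$ put
\[
C(\alpha)=\{b\in\Z: b\in\alpha J,\ b\equiv\alpha r\ (\mathrm{mod}\ Q_i),\ \gcd(b,K!)=1\}.
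\]
Then
\begin{equation}\label{size}
|C(\alpha)|=\frac{\alpha Y_i\rho_i}{Q_i},\qquad\text{where }\rho_i=\prod_{w_i<p\leq K}\Big(1-\frac1p\Big).
\end{equation}
A cell of level $i\leq R$ splits into \emph{subcells} of level $i+1$, and these divide each $C(\alpha)$ into parts of equal size.

For the rest of this section fix $i\leq R$ and a cell $C=(J,r)$ of level $i$. We drop the subscript $i$ and write $w'=w_{i+1}$, $Q'=Q_{i+1}$. For $h\in\Z^k$ let $\nu_p(h)$ be the number of classes modulo $p$ occupied by its coordinates, and put
\[
\mathfrak S(h)=\prod_{w<p\leq K}\Big(1-\frac{\nu_p(h)}p\Big)\Big(1-\frac1p\Big)^{-k}\gg1,\qquad F(h)=\frac{\one_{B(Q,X)}(h)}{\mathfrak S(h)}.
\]
Thus $0\leq F\ll1$, and $F$ has the same invariance as $B$. Put
\[
\mu=(Q/X)^{k-1}\,|\{h\in B(Q,X):h_1=0\}|\geq\beta.
\]
For $x\in\Z$ and $y\in\Z^{k-1}$ we split $F=F^\sharp+g$, where
\[
F^\sharp(x,y)=\E_{1\leq u\leq H}F(x+Q'u,y).
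\]
Finally let $\Omega_j=a_j\cdot C(\ell/a_j)$ and $\Omega=\Omega_2\times\cdots\times\Omega_k$. These sets depend on $\mathbf a$.

The lemmas below are stated for the types $1,\ldots,k$, with type $1$ distinguished. By symmetry they hold for any $k$ of the $s$ types, with any one of them distinguished. We write $a_*=a_1\cdots a_k$.

\begin{lem}\label{mean}
There is a $c_0=c_0(k,\gamma)>0$ such that, for every $\mathbf a$, the average of $F$ over $\Omega_1\times\Omega$ is at least $c_0\mu$.
\end{lem}

\begin{proof}
Consider $h\in B(Q,X)$ with $h_1=0$. Discard those for which $\gcd(a_j,h_j-h_l)>1$ for some $j\neq l$. There are $O(X^{k-1}/P)$ of these, which is less than half of the total.

For a remaining $h$ we count the $x$ with $x+h_j\in\Omega_j$ for all $j\leq k$. The conditions $x+h_j\in\ell J$ confine $x$ to an interval of length at least $\ell Y/2$. The other conditions are congruences modulo $(K!)^{\gamma+1}$. Their density is $1/Q$ at the primes up to $w$ taken together, $(1-1/p)/a_j$ at the prime $p\mid a_j$ for $j\leq k$, and $1-\nu_p(h)/p$ at the other primes up to $K$. So there are $\gg\ell Y\rho^k\mathfrak S(h)/(Qa_*)$ such $x$. By \eqref{size} we have $|\Omega_1\times\Omega|=(\ell Y\rho/Q)^k/a_*$. Hence each remaining $h$ contributes $\gg(Q/X)^{k-1}$ to the average.
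\end{proof}

\begin{lem}\label{degree}
For every slope $\alpha$ of type $1$,
\[
\E_{b\in C(\alpha)}\big(\E_{a_1\in\A_1}\E_{y\in\Omega}F^\sharp(a_1b,y)\big)^2\ll\mu^2.
\]
\end{lem}

\begin{proof}
Write $x=a_1b+Q'u$ and $y=(x+h_2,\ldots,x+h_k)$, where $h\in B(Q,X)$ and $h_1=0$. Let $\nu_p'$ be the number of classes modulo $p$ occupied by $h_2,\ldots,h_k$. For $y$ to lie in $\Omega$, no prime in $(w,w']$ may divide any $a_1b+h_j$. The conditions at the primes in $(w',K]$ are met by a proportion
\[
\ll\frac{a_1}{a_*}\prod_{w'<p\leq K}\Big(1-\frac{\nu_p'}p\Big)
\]
of the $u\leq H$. We divide by $\mathfrak S(h)$ and by $|\Omega|=(\ell Y\rho/Q)^{k-1}a_1/a_*$. Since $\nu_p(h)\leq\nu_p'+1$, a prime $p>w'$ then contributes
\[
\frac{(1-\nu_p'/p)(1-1/p)}{1-\nu_p(h)/p}\leq1+O(p^{-2}).
\]
Averaging over $a_1$ and using (iii), we find that the inner average in the lemma is
\[
\ll\Big(\frac QX\Big)^{k-1}\sum_h\prod_{w<p\leq w'}z_p(b,h),
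\]
where $z_p(b,h)$ is the number of $t\in(\Z/p\Z)^\times$ with $p\nmid\prod_j(t^\gamma b+h_j)$, divided by $p-\nu_p(h)$.

As $b$ runs over $C(\alpha)$, its residues modulo the primes in $(w,w']$ are independent and uniform on the reduced classes. Each $z_p$ has mean $1$ and equals $1+O(1/p)$, so its mean square is $1+O(p^{-2})$. Hence the product has mean square $O(1)$. Minkowski's inequality for the sum over $h$ completes the proof.
\end{proof}

The next lemma carries out the idea of Remark \ref{idea}. Its essential hypothesis is that $f$ does not depend on $a_1$.

\begin{lem}\label{dilate}
Let $\widetilde\Omega=\prod_{j=2}^k(a_j\Z\cap\ell J)$. For a slope $\alpha$ of type $1$, let $\varepsilon(\alpha)$ be the supremum of
\[
\big|\E_{a_1\in\A_1}\E_{b\in\Z\cap\alpha J}\E_{y\in\widetilde\Omega}\,f(b)\Psi(a_1,y)g(a_1b,y)\big|
\]
over all $f$ and $\Psi$ with values in $[-1,1]$. Then $\E_\alpha\varepsilon(\alpha)\ll w'^{-1/4}$.
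\end{lem}

\begin{proof}
First fix $\alpha$ and $a_1$, and extend $f$ and $\Psi$ by zero. Let $c$ run over the integers in $[0,\alpha)$. Let $y$ run over representatives of $\prod_{j=2}^ka_j\Z$ modulo translation by $\boldsymbol\ell=(\ell,\ldots,\ell)$. Put
\begin{gather*}
f_c(\theta)=\sum_zf(c+\alpha z)\ee(z\theta),\qquad \Psi_y(\theta)=\sum_z\Psi(a_1,y+z\boldsymbol\ell)\ee(-z\theta),\\
G_{x,y}(\theta)=\sum_zg(x+\ell z,y)\ee(-z\theta).
\end{gather*}
Since $g$ is translation invariant, the sum of $f\Psi g$ over $(\Z\cap\alpha J)\times\widetilde\Omega$ equals
\[
S=\int_0^1\sum_{c,y}f_c(\theta)\Psi_y(\theta)G_{a_1c,y}(\theta)\,d\theta.
\]
Put $U(\theta)=(\alpha Y^2)^{-1}\sum_c|f_c(\theta)|^2$. Cauchy's inequality, first in $(c,y)$ and then in $\theta$, gives
\begin{equation}\label{CS}
S^2\leq|\widetilde\Omega|\,\alpha Y^2\int_0^1U(\theta)\sum_{c,y}|G_{a_1c,y}(\theta)|^2\,d\theta.
\end{equation}

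The quantity $|G_{x,y}|$ is defined for all $(x,y)\in\Z^k$. It depends only on the class of $(x,y)$ modulo the group generated by $(1,\ldots,1)$ and $(\ell,0,\ldots,0)$. By the Chinese Remainder Theorem, the points $(a_1c,y)$ represent every class exactly $\ell/a_*$ times. The points with first coordinate in $[0,\ell)$ and second coordinate $0$ represent every class once. Define
\[
\sigma(\xi)=X^{1-k}\sum_{y}\Big|\sum_{x\in\Z}g(x,y)\ee(-x\xi)\Big|^2,
\]
where now $y$ runs over $\{0\}\times\Z^{k-2}$. By Parseval's identity modulo $\ell$, the sum over $c,y$ in \eqref{CS} is $a_*^{-1}X^{k-1}\sum\sigma(\xi)$, summed over the $\ell$ solutions of $\ell\xi\equiv\theta\pmod 1$. The number of terms in $S$ is $(\ell Y)^k/a_*$, and $|\widetilde\Omega|=(\ell Y)^{k-1}a_1/a_*$. Since $X\leq\ell Y$, we obtain
\begin{equation}\label{fiber}
\Big(\frac{a_*S}{(\ell Y)^k}\Big)^2\leq\int_0^1U(a_1\alpha\xi)\,\sigma(\xi)\,d\xi.
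\end{equation}

Neither $U$ nor $\sigma$ depends on $a_1$. Cut $\mathbb R/\Z$ into $Y$ equal arcs. By the large sieve inequality, the suprema of $U$ on these arcs have sum $O(1)$. Let $\pi_\alpha(\xi)$ be the largest proportion of $a_1\in\A_1$ for which $a_1\alpha\xi$ falls in a single arc. Averaging \eqref{fiber} over $a_1$ and then over $\alpha$ gives
\[
\E_\alpha\varepsilon(\alpha)^2\ll\int_0^1\E_\alpha\pi_\alpha(\xi)\,\sigma(\xi)\,d\xi.
\]
We also have $\sigma(\xi)=|1-\E_{u\leq H}\ee(Q'u\xi)|^2\sigma_F(\xi)$, where $\sigma_F$ is defined like $\sigma$ with $F$ in place of $g$. Parseval's identity gives $\int_0^1\sigma_F\ll1$. There are two kinds of $\xi$.

\medskip
\noindent\textbf{Case 1}: Suppose $\|Q'\xi\|\leq Q'/Y$. Then $\sigma(\xi)\ll(HQ'/Y)^2\sigma_F(\xi)$. As $Y$ is large, these $\xi$ contribute $O(1/w')$.

\medskip
\noindent\textbf{Case 2}: Suppose $\|Q'\xi\|>Q'/Y$. It suffices to show that $\E_\alpha\pi_\alpha(\xi)\ll w'^{-1/2}$. This is clear if $\pi_\alpha(\xi)=1/N$ for every $\alpha$. Otherwise $\|(a-a')\alpha\xi\|\leq1/Y$ for some $\alpha$ and some $a\neq a'$ in $\A_1$. Then $\xi$ lies within $1/Y$ of a reduced fraction $t/q$ with $q\leq(2P)^{\gamma s}$. In the present case $q\nmid Q'$, so $q>w'$.

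Now take any $\alpha$, and any $a,a'\in\A_1$ for which $a\alpha\xi$ and $a'\alpha\xi$ lie in the same arc. Then
\[
\|(a-a')\alpha t/q\|\leq\frac{1+(2P)^{\gamma s}}Y<\frac1q,
\]
so $q\mid(a-a')\alpha$. Since $q$ has $O(1)$ prime factors above $P$, all but a proportion $O(1/N)$ of the $\alpha$ are coprime to $q$. For these we get $a\equiv a'\pmod q$, and \eqref{spread} gives $\pi_\alpha(\xi)\ll w'^{-1/2}$.
\end{proof}

The coprimality conditions in $C(\alpha)$ are needed for admissibility. We now restore them with no loss depending on $K$.

\begin{lem}\label{square}
With $\alpha$ running over the slopes of type $1$,
\[
\E_\alpha\E_{b,b'\in C(\alpha)}\big(\E_{a_1\in\A_1}\E_{y\in\Omega}\,g(a_1b,y)g(a_1b',y)\big)^2\ll(Q\log w')^k\,w'^{-1/4}.
\]
\end{lem}

\begin{proof}
For any slope $\alpha$, the uniform measure on $C(\alpha)$ has density $u_\alpha(b)v(b)$ with respect to the uniform measure on $\Z\cap\alpha J$, where
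\[
u_\alpha(b)=Q\,\one_{b\equiv\alpha r\ (\mathrm{mod}\ Q)}\prod_{w<p\leq w'}\frac{\one_{p\nmid b}}{1-1/p},\qquad v(b)=\prod_{w'<p\leq K}\frac{\one_{p\nmid b}}{1-1/p}.
\]
Here $u_\alpha$ has period $Q'$ and mean $1$, and $u_\alpha\ll Q\log w'$. Expanding the square gives an average of
\begin{equation}\label{four}
g(a_1b,y)\,g(a_1b',y)\,g(a_1'b,y')\,g(a_1'b',y').
\end{equation}
For fixed $\alpha,a_1,a_1'$ the variables are $2k$ integers: $b$, $b'$, and the coordinates of $y$ and $y'$ divided by the corresponding $a_j$. Each has its own slope, ranges over the corresponding dilate of $J$, and carries a weight $uv$.

Add to each of these integers $Q't$ times its slope, where $1\leq t\leq K!$. This changes neither \eqref{four} nor the weights $u$. It alters the ranges by a proportion $O(Q'K!/Y)$, which is negligible since $Y$ is large in terms of $K$. We may therefore replace the product of the weights $v$ by its average over $t$.

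This average is a product $\prod_{w'<p\leq K}\chi_p$, where $\chi_p$ depends only on the variables modulo $p$. The $\chi_p$ have mean $1$ and are independent of each other and of the weights $u$. If $p$ divides none of the slopes, then $\chi_p=1+O(1/p)$. For the $O(1)$ other primes the same holds, except on a proportion $O(1/p)$ of the variables, where $\chi_p=0$. So the product has variance $O(1/w'+1/P)$, and replacing it by $1$ costs $O(w'^{-1/2})$.

Now fix $\alpha,b',a_1',y'$. The average over $a_1,b,y$ has the form treated in Lemma \ref{dilate}. Here $f(b)$ is a constant multiple of $u_\alpha(b)g(a_1'b,y')$, and $\Psi$ is a constant multiple of $g(a_1b',y)$ times the weights $u$ belonging to $y$. This average is therefore $O((Q\log w')^k\varepsilon(\alpha))$. The remaining weights have mean $1$, and the result follows.
\end{proof}

\section{A Random Family of Linear Forms}

\begin{proof}[Proof of Theorem \ref{family}]
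Take a rooted tree with levels $1,\ldots,R+1$, in which every node of level at most $R$ has $n$ children. Give the root any cell of level $1$. Give each child, independently, a uniformly random subcell of its parent's cell.

Let $\mathcal V$ be the set of pairs $(\lambda,\alpha)$, where $\lambda$ is a leaf and $\alpha$ is a slope. Then $|\mathcal V|=V$. For each pair choose $b_{\lambda,\alpha}$ independently and uniformly from $C_\lambda(\alpha)$, where $C_\lambda$ is the cell of $\lambda$. Below, $I$ denotes a $k$-element subset of $\{1,\ldots,s\}$. Call a set $\{(\lambda_j,\ell/a_j):j\in I\}$ an \emph{edge} if
\begin{equation}\label{edge}
(a_jb_{\lambda_j,\ell/a_j})_{j\in I}\in B.
\end{equation}
We claim that, with probability at least $1/2$, every $S\subset\mathcal V$ with $|S|\geq V/50$ contains an edge.

\medskip
\noindent\textbf{Step 1}: \emph{The averages over the tree.} Fix a node $v$ of level $i\leq R$, and let $F_i,\mu_i$ be the objects of the last section for that level. Let $\widehat m(v,\mathbf a,I)$ be the average of $F_i$ at the tuple in \eqref{edge}, as the $\lambda_j$ run over the leaves below $v$. Let $m(v,\mathbf a,I)\geq c_0\mu_i$ be the average in Lemma \ref{mean} for the cell of $v$.

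Next fix $j\in I$ and a slope $\alpha$ of type $j$, and form $F_i^\sharp$ and $g_i$ with the type $j$ distinguished. Let $\zeta$ stand for a choice of $a_j\in\A_j$ and of leaves $\lambda_l$ below $v$, for $l\in I\setminus\{j\}$. Write $F_i^\sharp[\lambda,\zeta]$ and $g_i[\lambda,\zeta]$ for the values at the tuple in \eqref{edge} with $\lambda_j=\lambda$. With $\lambda,\lambda'$ below $v$, put
\[
\widehat d(\lambda)=\E_\zeta F_i^\sharp[\lambda,\zeta],\qquad \widehat q=\E_{\lambda,\lambda'}\big(\E_\zeta\, g_i[\lambda,\zeta]g_i[\lambda',\zeta]\big)^2.
\]

Each of $(\widehat m-m)^2$, $\E_\lambda\widehat d(\lambda)^2$ and $\widehat q$ is an average of bounded terms involving at most $2k$ leaves. In all but a proportion $O(1/n)$ of the terms, these leaves lie below different children of $v$. Given the cell $C$ of $v$, the corresponding integers $b_{\lambda,\alpha}$ are then independent and uniform on the sets $C(\alpha)$. By Lemmas \ref{degree} and \ref{square}, the expected values of
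\[
(\widehat m-m)^2,\qquad \E_\lambda\widehat d(\lambda)^2,\qquad \E_\alpha\widehat q
\]
are respectively
\begin{equation}\label{expect}
\ll\frac1n,\qquad\ll\mu_i^2+\frac1n,\qquad\ll\frac{(Q_i\log w_{i+1})^k}{w_{i+1}^{1/4}}+\frac1n.
\end{equation}

\medskip
\noindent\textbf{Step 2}: \emph{Counting edges at one level.} Let $|S|\geq V/50$. Let $f_v(\alpha)$ be the proportion of leaves $\lambda$ below $v$ with $(\lambda,\alpha)\in S$, where a leaf counts as lying below itself. With $v$ running over the nodes of level $i$ and the $\lambda_j$ over the leaves below $v$, put
\[
\mathcal N_i=\frac1{\mu_i}\sum_I\E_v\E_{\mathbf a}\E_{(\lambda_j)}F_i\big((a_jb_{\lambda_j,\ell/a_j})_{j\in I}\big)\prod_{j\in I}\one_S(\lambda_j,\ell/a_j).
\]
If some $\mathcal N_i$ is positive, then $S$ contains an edge.

Replace the factors $\one_S(\lambda_j,\ell/a_j)$ by $f_v(\ell/a_j)$, one at a time. Apart from the factor $1/\mu_i$, each replacement makes an error of the form
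\[
\E_v\E_\alpha\E_{\lambda,\zeta}\big(\one_S(\lambda,\alpha)-f_v(\alpha)\big)\Psi_{v,\alpha}(\zeta)\big(g_i[\lambda,\zeta]+F_i^\sharp[\lambda,\zeta]\big),
\]
where $|\Psi_{v,\alpha}|\leq1$. By two applications of Cauchy's inequality, the part with $g_i$ is at most $\E_{v,\alpha}\widehat q^{\,1/4}$ in absolute value.

For the other part, suppose $\lambda$ and $\lambda'$ lie below the same child $v'$ of $v$. Then $a_jb_{\lambda,\alpha}$ and $a_jb_{\lambda',\alpha}$ are congruent modulo $Q_{i+1}$ and differ by less than $\ell Y_{i+1}$. Hence
\[
F_i^\sharp[\lambda,\zeta]-F_i^\sharp[\lambda',\zeta]\ll P^{\gamma s}Y_{i+1}/H_i.
\]
Up to an error of this size we may replace $\one_S(\lambda,\alpha)$ by $f_{v'}(\alpha)$. What is left is at most $\Delta_i(\E_{v,\alpha,\lambda}\widehat d(\lambda)^2)^{1/2}$ in absolute value, where
\[
\Delta_i^2=\sum_{j=1}^s\E_{\alpha\text{ of type }j}\,\E_v\,\E_{v'\text{ child of }v}\big(f_{v'}(\alpha)-f_v(\alpha)\big)^2.
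\]
For fixed $\alpha$, the values $f_v(\alpha)$ along a random branch form a martingale in $[0,1]$. Its increments are orthogonal, so
\begin{equation}\label{mart}
\Delta_1^2+\cdots+\Delta_R^2\leq s.
\end{equation}

After all the replacements we have $\mu_i^{-1}\sum_I\E_{v,\mathbf a}\,\widehat m\prod_{j\in I}f_v(\ell/a_j)$. For $z_1,\ldots,z_s\in[0,1]$,
\[
\sum_I\prod_{j\in I}z_j\geq z_1+\cdots+z_s-k+1,
\]
because both sides are affine in each variable and the inequality holds on $\{0,1\}^s$. With $z_j=f_v(\ell/a_j)$, the right side has average $s|S|/V-k+1\geq1$. Since $m\geq c_0\mu_i$, we conclude that
\begin{equation}\label{count}
\mathcal N_i\geq c_0-\mathcal E_i-\Delta_iD_i,
\end{equation}
where
\begin{align*}
\mathcal E_i&=\frac1{\mu_i}\sum_I\Big(\E_{v,\mathbf a}|\widehat m-m|+\sum_{j\in I}\E_{v,\alpha}\widehat q^{\,1/4}\Big)+c_1\frac{P^{\gamma s}Y_{i+1}}{\mu_iH_i},\\
D_i&=\frac1{\mu_i}\sum_I\sum_{j\in I}\big(\E_{v,\alpha,\lambda}\widehat d(\lambda)^2\big)^{1/2},
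\end{align*}
and $c_1=c_1(k,\gamma)>0$. Neither $\mathcal E_i$ nor $D_i$ depends on $S$.

\medskip
\noindent\textbf{Step 3}: \emph{Averaging over the levels.} We have $\mu_i\geq\beta_i$, and $w_{i+1}$, $n$ and $H_i$ were all chosen after $\beta_i$, with $H_i$ chosen after $P$ and $Y_{i+1}$. So by \eqref{expect} we may assume that $\mathcal E_i$ has expected value at most $c_0/8$, and that $D_i^2$ has expected value at most a constant $c_2=c_2(k,\gamma)$. By Markov's inequality, with probability at least $1/2$ we have both
\[
\E_{i\leq R}\mathcal E_i\leq c_0/2\qquad\text{and}\qquad\E_{i\leq R}D_i^2\leq4c_2.
\]
In that event \eqref{mart} and \eqref{count} give, for every $S$ with $|S|\geq V/50$,
\[
\E_{i\leq R}\mathcal N_i\geq\frac{c_0}2-\Big(\frac{4c_2s}R\Big)^{1/2}.
\]
This is positive once $R>16c_2s/c_0^2$, a condition involving only $k$ and $\gamma$. The claim is proved.

\medskip
\noindent\textbf{Step 4}: \emph{Enlarging each form to a class.} The collection of edges has at most $2^{2^V}$ possible values. We can therefore fix the cells of all the nodes, and a collection $\mathcal H$ of subsets of $\mathcal V$, with two properties. Every $S\subset\mathcal V$ with $|S|\geq V/50$ contains a member of $\mathcal H$. Also, the collection of edges equals $\mathcal H$ for a proportion at least $2^{-2^V-1}$ of the points of $\prod_{(\lambda,\alpha)}C_\lambda(\alpha)$.

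Each factor of this product has at least $Y_{R+1}/K!$ elements, and $Y_{R+1}$ was chosen after $V$, $T$ and $K$. By Theorem \ref{box} there are subsets $Z_{\lambda,\alpha}\subset C_\lambda(\alpha)$ of size $VT$ such that every choice of $b_{\lambda,\alpha}\in Z_{\lambda,\alpha}$ produces the edges $\mathcal H$. Shrink these subsets so that they are pairwise disjoint and of size $T$. Let the class indexed by $(\lambda,\alpha)$ consist of the forms
\[
\alpha m+b,\qquad b\in Z_{\lambda,\alpha}.
\]

These $VT$ forms are distinct. If $p\leq K$, none of them vanishes modulo $p$ at $m=0$. If $p>K$, then $p$ divides no slope, so the forms have at most $VT<p$ roots modulo $p$ in all. Hence the family is admissible.

Finally, take a subfamily meeting at least $V/50$ classes. The indices of these classes contain a member $\{(\lambda_j,\ell/a_j):j\in I\}$ of $\mathcal H$. For each $j\in I$ pick a form $L_j(m)=(\ell/a_j)m+b_j$ of the subfamily from the corresponding class. Then $a_jL_j(m)=\ell m+a_jb_j$, and $(a_jb_j)_{j\in I}\in B$ by \eqref{edge}. This is \eqref{relation}.
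\end{proof}

\begin{rem}
The integer $M$ cannot be removed by this argument. Take $k=2$ and consider forms with odd coefficients. The determinant of $\alpha m+b$ and $\alpha'm+b'$ is $2$ modulo $4$ exactly when $\alpha b\not\equiv\alpha'b'\pmod4$. So at least half of the forms in any such family have no determinant of this kind between them, and Theorem \ref{classes} does not prevent all the primes from falling in that half. In particular, we obtain nothing about the shift $2$.
\end{rem}

\end{document}
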